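\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[margin=1in]{geometry}

\title[The pants length of a random surface]{Random ribbon graphs\\and the pants length of a random surface}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Random surfaces, pants decompositions, Bers' constant, ribbon graphs, expanders}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}

\newcommand{\eps}{\varepsilon}
\newcommand{\pl}{\mathrm{pl}}
\newcommand{\tpl}{\mathrm{tpl}}
\newcommand{\plog}{\mathrm{polylog}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cF}{\mathcal{F}}

\begin{document}

\begin{abstract}
The pants length of a surface is the least $L$ for which it can be cut into three-holed spheres along curves of length at most $L$. We prove that the pants length of a Weil--Petersson random surface of genus $g$ is $g^{1/6+o(1)}$, in probability and in expectation. The exponent is the same, in probability, for surfaces glued at random out of hyperbolic or Riemannian triangles. The lower bound is due to Guth, Parlier and Young, who asked for the true value. The previous upper bound was linear in $g$.

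Our upper bound holds for every hyperbolic surface whose Cheeger constant is not too small. It rests on an embedding theorem for ribbon graphs, which we prove by random methods.
\end{abstract}

\maketitle

\section{Introduction}

A closed orientable surface of genus $g\geq2$ can be cut into three-holed spheres along $3g-3$ disjoint curves. Once the surface has a metric, one would like to know how short these curves can be. The \emph{pants length} $\pl(X)$ is the minimum, over all pants decompositions of $X$, of the length of the longest curve. The \emph{total pants length} $\tpl(X)$ is the minimum of the sum of the lengths. Here each curve is given the infimal length of its free homotopy class.

For hyperbolic surfaces of a given genus, the supremum of $\pl$ is Bers' constant. Buser showed that it is at least of order $\sqrt g$, and Buser and Sepp\"al\"a that it is $O(g)$ \cite{Bus,BS}. The resulting bound $O(g^2)$ on $\tpl$ was recently improved by Parlier to $O((g\log g)^{3/2})$ \cite{Par}. For the longest curve, the bound has stayed linear.

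There are two classical ways to ask the question for a typical surface. One can sample from moduli space with the Weil--Petersson measure \cite{Mir}, or one can glue $2N$ triangles at random \cite{BM}. In both cases the shortest curves are well understood. Petri \cite{Pet} proved that in the gluing model the bottom of the length spectrum has a Poisson limit, and Mirzakhani and Petri \cite{MP} did the same in the Weil--Petersson model. Systems of many \emph{disjoint} curves behave very differently. Guth, Parlier and Young \cite{GPY} showed by counting that in both models $\tpl\geq g^{7/6-\eps}$, and hence $\pl\geq g^{1/6-\eps}$, with probability tending to $1$. They asked what the average pants length of a random surface is, whether it is close to Bers' constant, and whether it concentrates. We answer these questions at the level of the exponent.

\begin{thmA}
Let $X_g$ be a Weil--Petersson random surface of genus $g$. For every $\eps>0$,
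$$\lim_{g\to\infty}\mathbb P\left[g^{1/6-\eps}\leq \pl(X_g)\leq g^{1/6+\eps}\right]=1 .$$
Moreover $\mathbb E[\pl(X_g)]=g^{1/6+o(1)}$. Both statements hold for $\tpl$ with $7/6$ in place of $1/6$.
\end{thmA}

The same exponent appears for both kinds of metric studied in \cite{Pet}.

\begin{thmB}
Let $X_N$ be a random gluing of $2N$ triangles, in the compact hyperbolic model or in any Riemannian model. For every $\eps>0$,
$$\lim_{N\to\infty}\mathbb P\left[N^{1/6-\eps}\leq \pl(X_N)\leq N^{1/6+\eps}\right]=1 .$$
\end{thmB}

The only property of a random surface that the upper bound uses is expansion. Write $h$ for the Cheeger constant.

\begin{thmC}
Let $A,\eps>0$. If $g$ is large enough, every closed hyperbolic surface $X$ of genus $g$ with $h(X)\geq(\log g)^{-A}$ satisfies $\pl(X)\leq g^{1/6+\eps}$.
\end{thmC}

All three theorems come from a statement about graphs. For a graph, $h$ is the minimum of $|\partial S|/|S|$ over nonempty sets $S$ containing at most half of the vertices, where $\partial S$ is the set of edges leaving $S$.

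\begin{thmD}
Let $A,\eps>0$ and let $N$ be large enough. Let $Y$ be a ribbon graph with $N$ vertices of degree at most $3$. Suppose that $h(Y)\geq(\log N)^{-A}$ and that all faces have length at most $(\log N)^A$. Then the thickening of $Y$ can be cut into spheres with at most three holes along disjoint curves, each homotopic to a closed walk of at most $N^{1/6+\eps}$ edges.
\end{thmD}

Here is where $1/6$ comes from. There are about $g^{2g}$ cubic ribbon graphs of genus $g$ with one face, and about $L^{6g}$ ways to draw such a graph with edges of length $L$ on a fixed surface. So one cannot hope to draw all of them unless $L$ is at least about $g^{1/3}$. We show that this is enough if a negligible number of handles may be added. We also show that any two such graphs have a midpoint, which can be drawn on both with $L$ about $g^{1/6}$. Applied to one half of a surface and the mirror image of the other half, this makes the surface look like a double, and a double has an obvious pants decomposition. Further handles deal with the part that is left over. Finally, in an expander all the added handles can be supplied by the surface itself.

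Some remarks are in order:
\begin{itemize}[leftmargin=0.2in]
\item[-] The pants length of a typical surface is far below Bers' constant. We prove nothing about Bers' constant itself, and we do not determine the factor $g^{o(1)}$.
\item[-] Theorem C applies to the congruence covers of a compact arithmetic surface, which have a uniform spectral gap. This gives one direction of the comparison between arithmetic and random surfaces asked for in \cite{GPY}.
\item[-] Theorem C needs no assumption on the systole.
\end{itemize}

The text is organized as follows:
\begin{itemize}[leftmargin=0.2in]
\item[-] Section \ref{s_models} describes the models, and Section \ref{s_emb} collects general facts on embeddings.
\item[-] Sections \ref{s_small} and \ref{s_full} prove the embedding theorem.
\item[-] Section \ref{s_pants} proves Theorem D.
\item[-] Section \ref{s_final} deduces Theorems A, B and C.
\end{itemize}

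\section{The models}\label{s_models}

\subsection{Random surfaces}
In the gluing model, the sides of $2N$ oriented triangles are paired uniformly at random. Ideal triangles glued without shear give a cusped surface $S_O$. Its conformal compactification $S_C$ is the \emph{compact hyperbolic model}. A \emph{Riemannian model} uses instead a fixed Riemannian metric on the triangle that is compatible with the gluings; see \cite{Pet}. All Riemannian models are uniformly bi-Lipschitz to the one made of equilateral Euclidean triangles. We need the following known results.

\begin{thm}[\cite{GPY}]\label{t_gpy}
Let $\eps>0$. With probability tending to $1$, we have $\tpl\geq g^{7/6-\eps}$ in the Weil--Petersson model and $\tpl\geq N^{7/6-\eps}$ in the equilateral model.
\end{thm}

\begin{thm}\label{t_exp}
There is a $c>0$ with the following properties.
\begin{enumerate}[label=(\alph*),leftmargin=0.3in]
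\item In the Weil--Petersson model, $\mathbb P[h(X_g)\leq c]=O(g^{-9/10})$.
\item In the gluing model the following hold with probability tending to $1$. The genus is at least $N/3$. The dual cubic graph and $S_C$ both have Cheeger constant at least $c$. Every closed geodesic of $S_C$ is homotopic to the image of a geodesic of $S_O$ that is at most twice as long.
\end{enumerate}
\end{thm}

Part (a) follows from the estimate $\mathbb P[\lambda_1\leq\frac14-b^2]=O(g^{1-4b+o(1)})$ of Lipnowski and Wright \cite{LW} and Buser's inequality $\lambda_1\leq 2h+10h^2$ \cite{Bus2}. For (b) see \cite{Bol,Bro,BM}.

\subsection{Ribbon graphs and tubes}\label{s_graphs}
From now on a \emph{graph} is an oriented ribbon graph with all degrees at most $3$, not necessarily connected. Its thickening $S(\Gamma)$ consists of \emph{vertex disks} and \emph{bands}. The \emph{faces} are the boundary components of $S(\Gamma)$, and $g(\Gamma)$ is the sum of the genera of its components.

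To attach a \emph{tube} we remove two small disks, the \emph{feet}, from vertex disks and glue in an annulus, respecting the orientation. Paths cross bands and tubes from end to end, and the \emph{length} of a path is the number of these crossings. We say that $\Gamma$ \emph{embeds in $\Delta$ with stretch $K\geq 1$ and $q$ tubes} if, after at most $q$ tubes are attached to $S(\Delta)$, it can be embedded there with the correct cyclic orders, with vertices in vertex disks, and with edges of length at most $K$. A multicurve \emph{decomposes} a surface if all complementary components are spheres with at most three holes.

Throughout, $N$ is large and
$$T=\exp\left((\log N)^{1/5}\right).$$
In Sections \ref{s_emb}--\ref{s_full} all graphs that we embed, or embed into, have $O(N)$ edges. \emph{Few} means $O(N/T)$. We write $\Gamma\preceq_K\Delta$ if $\Gamma$ embeds in $\Delta$ with stretch $KT^{O(1)}$ and few tubes, and we omit $K$ when $K=1$. Implied constants may depend on fixed parameters such as $\eps$, but not on $N$.

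The following facts will be used freely.
\begin{enumerate}[label=(\roman*),leftmargin=0.35in]
\item Embeddings compose. Stretches multiply and numbers of tubes add.
\item If $\Gamma$ embeds in $\Delta$ with $q$ tubes, then $g(\Gamma)\leq g(\Delta)+q$.
\item Any edge can be drawn through a tube of its own. So graphs that differ in $q$ edges embed in each other with stretch $1$ and $q$ tubes. Also, an embedding of \emph{total} length $O(KN)$ with few tubes gives $\Gamma\preceq_K\Delta$, since few edges are longer than $KT$.
\item If $\Gamma$ is embedded with total length $L$, then $S(\Gamma)$ is decomposed by curves of length at most $2L$. Indeed, add the bands one at a time and take all boundary curves that appear.
\item Call disjoint curves and proper arcs in $S(\Gamma)$ \emph{tight} if they never turn back into the band they have just left. Cutting along them gives $S(\widetilde\Gamma)$, where the vertices of $\widetilde\Gamma$ are the pieces of the vertex disks and its edges are the strips of the bands. Each vertex disk contains at most one vertex of $\widetilde\Gamma$ of degree $3$.
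\end{enumerate}
The \emph{core} of a graph is the cubic graph obtained by repeatedly removing leaves, discarding components without a vertex of degree $3$, and suppressing vertices of degree $2$.

\subsection{Diagrams and blocks}
A \emph{diagram} is a graph consisting of oriented circles and of chords attached on their left sides. If $\sigma$ is the permutation of the endpoints along the circles and $\tau$ is the matching given by the chords, we denote it by $D(\sigma,\tau)$. It has an inner face for each cycle of $\sigma$ and an outer face for each cycle of $\sigma\tau$. A \emph{block} is a diagram with one circle and one outer face. A block of genus $g$ has $2g$ chords. Circles can be \emph{merged} by cutting them open and joining the ends. This turns $k$ blocks into one block of the same total genus and changes $O(k)$ edges.

The next lemma is a standard construction; compare \cite{Par}.

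\begin{lem}\label{l_block}
(a) The thickening of a connected graph contains a block of the same genus that uses every band at most twice.

(b) Let $U$ be a block of genus at most $N$, and let $g_1+\dots+g_M\leq g(U)$ with $M\leq T^2$. Then there are blocks $U_i$ of genus $g_i$ with $U_1\sqcup\dots\sqcup U_M\preceq U$.
\end{lem}

\begin{proof}
In a connected graph with several faces, some edge borders two different faces. Deleting it preserves connectedness and genus. For (a), do this until one face is left. Then take the boundary of a neighborhood of a spanning tree as the circle, and the other edges as chords.

For (b), delete a chord from $U$, and then a chord bordering both resulting outer faces. This leaves a block of genus one less. So there are nested blocks $W_0\subset\dots\subset W_M\subset U$ with $g(W_i)=g_1+\dots+g_i$. Let $U_i$ consist of the outer face of $W_{i-1}$ and the chords of $W_i\setminus W_{i-1}$. These blocks can be drawn disjointly, each with total length $O(N)$.
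\end{proof}

\section{Embeddings of ribbon graphs}\label{s_emb}

\subsection{Turning tubes into edges}
Many feet may lie in one vertex disk, and an embedded graph may wind around them. This costs only a logarithm.

\begin{lem}\label{l_hub}
Let $\Gamma$ be embedded in $\Delta$ with $q\leq N^2$ tubes. After removing from each tube a disk that misses $\Gamma$, the surface is $S(\Delta')$ for a graph $\Delta'$ with the following properties.
\begin{enumerate}[label=(\alph*),leftmargin=0.3in]
\item $\Delta'$ arises from $\Delta$ by replacing each vertex that carries $k\geq1$ feet by a graph with $O(k)$ vertices inside its disk, and adding one edge for each tube.
\item An edge of $\Gamma$ or a face of $\Delta$ of length $\ell$ has length $O((\ell+1)\log N)$ in $\Delta'$. The $q$ new faces have length $O(\log N)$.
\end{enumerate}
\end{lem}

\begin{proof}
Remove a lengthwise strip from each tube, so that it becomes a band. Consider a vertex disk with $k$ holes, and mark a free point on each of its $k+1$ boundary circles. Using a spanning tree of the adjacency graph of the regions cut out by $\Gamma$, join the marked points by a tree that crosses each segment of an edge of $\Gamma$ in the disk at most once. Walking around this tree gives $k$ disjoint arcs that link the boundary circles in a chain and together cross each segment at most twice.

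Cutting along these arcs presents the holed disk as a single vertex with $k$ loops. Replace this vertex, which has degree $O(k)$, by a balanced binary tree. Each segment, each old corner and each hole then has length $O(\log N)$.
\end{proof}

\subsection{Reversing an embedding}

\begin{lem}\label{l_fill}
Let $\Gamma$ have few faces and lie in a closed surface $F$, so that all components of $F\setminus\Gamma$ are planar. If $\Delta$ is embedded in $F$ and crosses $\Gamma$ transversally in $O(KN)$ points, then $\Delta\preceq_K\Gamma$.
\end{lem}

\begin{proof}
Slide the crossings along the edges of $\Gamma$ into its vertex disks. Divide the faces of $\Gamma$ into few intervals of length at most $T$. Each component of $F\setminus S(\Gamma)$ is planar, so we can place a copy of it, with its part of $\Delta$, in an unused spot of a vertex disk. Attach one tube for each interval, leading from the interval to the corresponding place on the copy. The strands of $\Delta$ that cross the interval are led in parallel along it and through this tube. The total length is $O(TKN)$.
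\end{proof}

\begin{lem}\label{l_comp}
Suppose that $\Gamma\preceq_K\Delta$ and that $\Delta$ has few components.
\begin{enumerate}[label=(\alph*),leftmargin=0.3in]
\item If $\Gamma$ has few faces, there is a block $J$ with $\Gamma\sqcup J\preceq_K\Delta$ and $\Delta\preceq_K\Gamma\sqcup J$.
\item If $\Gamma$ has few components and $g(\Gamma)\geq g(\Delta)-O(N/T)$, then $\Delta\preceq_K\Gamma$.
\end{enumerate}
If the given embedding uses $q\leq N$ tubes, then (a) holds with $O(q+N/T)$ tubes.
\end{lem}

\begin{proof}
The graph $\Delta'$ of Lemma \ref{l_hub} differs from $\Delta$ in $O(q)$ edges. So we may assume that there are no tubes, and that $\Gamma$ has total length at most $\Lambda=KNT^{O(1)}$. By adding isolated vertices we may also assume that $\Gamma$ meets every component. Let $F$ be $S(\Delta)$ with its faces capped, and let $\Sigma$ be the complement in $F$ of a thin neighborhood of $\Gamma$. Then $\Sigma$ has few components.

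Take $\partial\Sigma$, the parts in $\Sigma$ of the boundaries of all vertex disks and bands, and enough extra edges inside vertex disks to make all regions disks. After splitting vertices, this is a cellular graph $G$ in $\Sigma$ with $O(\Lambda)$ edges, each of length at most $1$. Apply Lemma \ref{l_block}(a) to each component of $G$. We get a union $J$ of few blocks, disjoint from $\Gamma$ and of total length $O(\Lambda)$. Hence $\Gamma\sqcup J\preceq_K\Delta$.

Since $J$ carries all the genus of $\Sigma$, the components of $F\setminus(\Gamma\cup J)$ are planar. The graph $\Delta$ can be drawn close to the boundaries of its own disks and bands, and then it crosses $\Gamma\cup J$ in $O(\Lambda)$ points. Lemma \ref{l_fill} gives $\Delta\preceq_K\Gamma\sqcup J$. Merging the blocks of $J$ proves (a).

For (b), delete edges until every component of $\Gamma$ has one face, and apply (a). By (ii), $J$ has few edges, so it can be supplied by tubes.
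\end{proof}

In particular, the embedding in Lemma \ref{l_block}(b) can be reversed when $\sum g_i=g(U)$.

\subsection{Random diagrams in an arbitrary block}
A \emph{uniform diagram} on $n$ points has one circle and a uniformly random perfect matching as its chords. One random permutation is enough to turn a whole block into uniform diagrams.

\begin{lem}\label{l_random}
Let $n\leq N/T$ be a multiple of $4$, let $M\leq T^2$, and let $U$ be a block with $Mn/4\leq g(U)\leq N$. There are uniform diagrams $L_1,\dots,L_M$ on $n$ points, in general not independent, such that with probability $1-o(1)$ each has at most $\sqrt N$ faces and $L_1\sqcup\dots\sqcup L_M\preceq U$.
\end{lem}

\begin{proof}
Split $U$ into $M$ blocks on $n$ points. The outer face of each is an $n$-cycle. So we can label them, one after the other, as $D(\sigma_0\tau_1\cdots\tau_{i-1},\tau_i)$ for a fixed $n$-cycle $\sigma_0$.

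For a permutation $\sigma$, define a graph $H(\sigma)$ as follows. Start with the circles of $\sigma$ and attach at each point $x$, on the left, a path $x,x_1,\dots,x_M$. Join $x_i$ to $(\tau_ix)_i$ by an edge, always leaving the paths on the same side. For the appropriate side, the outer faces of the first $i-1$ levels visit the paths in the order $\sigma\tau_1\cdots\tau_{i-1}$. Together with the edges of level $i$ they form a copy of
$$D_i(\sigma)=D(\sigma\tau_1\cdots\tau_{i-1},\tau_i).$$
These copies are disjoint and each has total length $O(N)$. Thus $\bigsqcup D_i(\sigma)\preceq H(\sigma)$. The graph $H(\sigma_0)$ has two faces and therefore genus $Mn/4$, and it differs from $H(\sigma)$ in few edges. By Lemma \ref{l_comp}(b),
$$\textstyle\bigsqcup D_i(\sigma)\preceq H(\sigma)\preceq H(\sigma_0)\preceq\bigsqcup D_i(\sigma_0)\preceq U .$$

Now choose $\sigma$ uniformly. Every $\sigma\tau_1\cdots\tau_i$ is uniform and has $O(\log n)$ cycles on average. With probability $1-o(1)$ they have at most $N^{1/3}$ cycles in total. After a random relabeling, $D_i(\sigma)$ is $D(\sigma',\tau')$ with $\sigma',\tau'$ independent and uniform. Merge its circles by a rule that depends only on $\sigma'$ to get $L_i$.
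\end{proof}

\section{Embedding a block of small genus}\label{s_small}

We now show that, for small $t$, stretch $N^t$ suffices to embed any block of genus almost $3t\,g(U)$ in $U$. We repeatedly cut a random diagram along a system of short arcs. Each cut offers many choices, and we use these choices to draw edges of the prescribed block. Fix $0<\eps<1/100$ and put $E=2\lfloor N/4T\rfloor$.

\subsection{Systems of short arcs}

\begin{lem}\label{l_arcs}
There are integers $K\geq5^{1/\eps}$ and $A$, depending only on $\eps$, such that the following holds with $P=\lfloor AE/\log N\rfloor$. Let $G$ be a cubic graph with at most $2E$ vertices, and let $G^\circ$ be a subgraph of girth at least $\frac12\log_2E$ with $-\chi(G^\circ)\geq(1-2\eps)E$. Then there are a set $\Omega\subset\partial S(G)$ of at most $P$ points, lying in components that contain cycles of $G^\circ$, and a set $\cR$ of perfect matchings of $\Omega$, such that:
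\begin{enumerate}[label=(\alph*),leftmargin=0.3in]
\item each $R\in\cR$ is realized by disjoint tight arcs that use each band at most $4K$ times;
\item each point has at most $N^\eps$ different partners as $R$ varies;
\item $\log|\cR|\geq(3-8\eps)E\log K$.
\end{enumerate}
\end{lem}

\begin{proof}
The core of $G^\circ$ has at least $(3-6\eps)E$ edges. Give each of them an even weight in $[2K,4K)$. The triangle inequalities hold at every vertex, so this defines a tight multicurve $\lambda$ in $S(G)$. There are at least $K^{(3-6\eps)E}$ choices.

Let $\ell=\lfloor\frac\eps4\log_2N\rfloor$ and select each edge in the support independently with probability $a/\ell$, where $a$ is a large constant. Cut the strands of each selected band at one of its ends. Lead the loose ends, in parallel, to the adjacent boundary, where $8K$ possible endpoints have been reserved. Discard closed curves and arcs longer than $2\ell+1$.

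Any $\ell$ consecutive edges along $\lambda$ are distinct, by the girth assumption. So a given strand is discarded with probability at most $2e^{-a}$. The expected number of bands that lose a strand is at most $24Ke^{-a}E$, which is below $\eps E/10$ for $a$ large in terms of $K$. By Markov's inequality there is a selection of at most $9aE/\ell$ edges such that, for at least half of all $\lambda$, at most $\eps E$ bands lose a strand. Fix this selection and keep only these $\lambda$. At the cost of a factor $e^{o(E)}$ we may also assume that they all use the same set $\Omega$ of endpoints. Let $\cR$ be the set of resulting matchings.

Property (a) is clear, and (b) holds because the arcs are short. By the girth assumption again, the endpoints of a short arc determine its path. So a matching determines all but $\eps E$ of the weights, and comes from at most $2^{3E}K^{\eps E}$ multicurves. This gives (c) for $K$ large.
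\end{proof}

\subsection{Short circuits after cutting}
A \emph{child} of a cubic graph $G$ is any graph obtained by cutting along at most $P$ arcs as in Lemma \ref{l_arcs}(a), deleting at most $P$ edges, and passing to the core. This increases neither the number of vertices nor the first Betti number, and it lowers $-\chi$ by at most $2P$.

Call a circuit of $G$ \emph{small} if it is shorter than $\frac12\log_2E$ or lies in a component of $G$ with fewer than $\sqrt E$ vertices. Call $G$ \emph{good} if some set of at most $\eps E$ edges meets all small circuits. We will have no control over which children we visit, so we treat all of them.

\begin{lem}\label{l_girth}
There is a $\delta>0$ such that, with probability $1-o(1)$, every descendant within $\delta\log N$ generations of a uniform diagram on $2E$ points is good and has $-\chi\geq(1-\eps)E$.
\end{lem}

\begin{proof}
The statement on $\chi$ holds if $2A\delta\leq\eps$. All graphs that occur have at most $2E$ vertices and first Betti number at most $E+1$. We count such graphs up to isomorphism.

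If $G$ is not good, we can delete $k=\lceil\eps E\rceil$ edges one after the other, each lying on a small circuit that is still intact. Encode $G$ as follows. Record a spanning forest of what remains, with all other half-edges as stubs, and mark the stubs of the deleted edges. There are $e^{O(E)}$ possibilities. Record the pairing of the unmarked stubs, for which there are at most $(2E+2)^{E+1-k}$ possibilities. For one stub of each deleted edge, record either the left and right turns along its short circuit, or its partner within its small component. This gives $O(\sqrt E)$ possibilities per edge. The order of deletion need not be recorded: at every stage of decoding, some missing edge can be found using known edges only. So at most $e^{O(E)}E^{E-\eps E/2}$ graphs are not good.

Next, a graph has at most $e^{CE}$ parents, with $C=C(\eps)$. Indeed, the cut graph $\widetilde G$ of (v) has $O(KE)$ vertices and edges. It is recovered from the child by subdividing, attaching trees, adding components with at most one circuit, and restoring at most $P$ edges. The parent is then recovered by regluing at most $P$ pairs of boundary intervals. There are $e^{O(KE)}N^{O(P)}$ ways to do all this.

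Finally, a given graph arises from $O(E)$ of the $(2E-1)!!\geq(E/e)^E$ matchings. The probability of having a descendant that is not good is therefore at most $e^{O(E)}N^{C\delta E}E^{-\eps E/2}$. This tends to $0$ for small $\delta$.
\end{proof}

\subsection{Routing}
The next lemma says that random connections turn every factor of about $N$ in $|\cR|$ into one prescribed edge. Its proof is a collision estimate of the kind used for the leftover hash lemma \cite{ILL}.

\begin{lem}\label{l_route}
For every $B$ there is a $\beta$ such that the following holds for large $N$. Let $|\Omega|=p\leq\min(N,Bm)$, where $m\geq\sqrt N$. Let $\cR$ be a set of perfect matchings of $\Omega$ in which each point has at most $N^\eps$ partners, and suppose that
$$\log|\cR|\geq(1+4\eps)\,m\log N .$$
Add points $a_1,b_1,\dots,a_m,b_m$. From every point to every point draw an independent Poisson number of arrows, with mean $\beta/p$. Given $R\in\cR$, a \emph{route} for $i$ is a sequence of distinct pairs $x_1y_1,\dots,x_ry_r\in R$ with arrows
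$$a_i\to x_1,\qquad y_j\to x_{j+1}\ \ (j<r),\qquad b_i\to y_r .$$
Then $R$ can be chosen, depending on the arrows, so that on average at least $(1-3\eps)m$ indices have pairwise disjoint routes.
\end{lem}

\begin{proof}
Put $\theta=\eps/B$ and $k=\lceil B/\eps\rceil$. Give each point of $\Omega$ and each $a_i$ an infinite list of independent uniform points of $\Omega$. An initial segment, of Poisson length with mean $\beta$, gives its arrows into $\Omega$. The arrows from the $b_i$ will be sampled later.

\emph{The runs.} Choose $R\in\cR$ uniformly and independently of the lists. We expose its pairs in $m$ runs. Run $i$ starts at $a_i$. In each step we take the first unexposed point $x$ on the list of the current point, expose $x$ and $y=R(x)$, and move to $y$. The \emph{cost} of the step is minus the logarithm of the conditional probability of this value of $R(x)$. The run ends as soon as its total cost reaches $\log N$, in which case it is \emph{complete}, or otherwise after $k$ steps. We start no further run once fewer than $\theta p$ points are unexposed.

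Since $x$ has at most $N^\eps$ possible partners, the amount by which the cost of a step exceeds $2\eps\log N$ has mean at most $N^{-\eps}$. So with probability $1-o(1)$ the total cost of all runs is less than $(1+3\eps)m\log N$. Then more than $N^{\eps m}\geq N^{\theta p}$ matchings remain possible, so more than $\theta p$ points are unexposed and all $m$ runs took place. At most $p/k\leq\eps m$ of them are incomplete. A step uses an entry of a list that is not an arrow with probability at most $e^{-\beta\theta/2}$, so a run does so with probability at most $ke^{-\beta\theta/2}$.

\emph{The endpoint of a run is spread out.} Let $\cF_i$ be generated by all lists and the first $i-1$ runs. Let $\mu(y)$ be the probability, given $\cF_i$, that run $i$ is complete and ends at $y$. We claim that
\begin{equation}\label{e_coll}
\mathbb E\sum_y\mu(y)^2\leq\frac1N+\frac{32k^2}{\theta p}.
\end{equation}
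The left side is the probability that two versions of run $i$, using the same lists and conditionally independent matchings $R,R'$, are complete and end at the same point. Given $\cF_i$, each complete run has probability at most $1/N$. This accounts for identical versions.

Otherwise the versions separate at a step with $R(x)\neq R'(x)$. Finish the first version and then the second, revealing lists only when they are read. Until some point is seen twice, each step reads a new list. The new point, and hence also its partner, is then uniform on a set of at least $\theta p/2$ points. There are at most $4k$ points in all, so a repetition has probability at most $32k^2/(\theta p)$. Without a repetition the endpoints differ. This proves \eqref{e_coll}.

\emph{The last arrow.} Condition on $\cF_i$. Let $\Pi$ be a Poisson process on $\Omega$ with mean $\beta/p$ at each point. Let $\Pi'$ be such a process, independent of run $i$, with the endpoint of that run added if it is complete. The law of $\Pi'$ has density
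$$1+\sum_y\mu(y)\left(\frac p\beta\,\Pi(y)-1\right)$$
with respect to the law of $\Pi$, and this density has variance $\frac p\beta\sum\mu(y)^2$. So run $i$ and the arrows $\Pi$ from $b_i$ can be coupled in such a way that, on average, $\Pi\neq\Pi'$ has probability at most $(33k^2/\beta\theta)^{1/2}$.

We do this for $i=1,\dots,m$ in turn. Given the past, the arrows from $b_i$ always have the same law, so all arrows have the required joint distribution. The runs keep their joint law with the lists. If run $i$ is complete, uses only arrows, and $\Pi=\Pi'$, then it is a route for $i$. Taking $\beta$ large proves the lemma.
\end{proof}

\subsection{The embedding}

\begin{lem}\label{l_most}
There is a $t_0>0$ such that the following holds. Let $(\log N)^{-1/2}\leq t\leq t_0$, and let $U,V$ be blocks with $g(U)\leq N$ and $N/\sqrt T\leq g(V)\leq(3-30\eps)\,t\,g(U)$. Then there are a graph $V^-$ and a block $V'$ with
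$$V^-\preceq_{N^t}U,\qquad V\preceq V^-\sqcup V',\qquad g(V')\leq18\eps\,g(V).$$
\end{lem}

\begin{proof}
Let $m$ be the largest even integer with $(1+4\eps)m\log N\leq(3-8\eps)E\log K$. Then $P/m$ is bounded, and we take $\beta$ from Lemma \ref{l_route}. Put
$$s=\left\lfloor\frac{t\log N}{\log 5K}\right\rfloor,\qquad M=\left\lfloor\frac{2(1-\eps)g(U)}E\right\rfloor,\qquad n=16\lceil\beta P\rceil .$$
Since $\log5K\leq(1+\eps)\log K$, we have $Msm/2\geq(3-30\eps)t\,g(U)$. So we can split $V$ into blocks $V_{ij}$ with $m$ chords each, indexed by some of the pairs $i\leq M$, $j\leq s$, losing less than $m$ of its genus. For each $i$ we use an initial interval of the indices $j$.

If $t_0$ is small, then $sMn/4\leq\eps g(U)$ and $s+1\leq\delta\log N$. Split $U$ into one block of genus $ME/2$ and $s$ blocks of genus $Mn/4$. Apply Lemma \ref{l_random} to these independently. We get uniform diagrams $L_i$ on $2E$ points and $L_{ij}$ on $n$ points, whose disjoint union is $\preceq U$ with probability $1-o(1)$. For fixed $i$, the diagrams $L_i,L_{i1},\dots,L_{is}$ are independent.

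\emph{One value of $i$.} We may suppose that $L_i$ has at most $\sqrt N$ faces and satisfies Lemma \ref{l_girth}; otherwise we skip $i$. Let $G_0$ be a child of $L_i$ with one face, obtained without cutting. Suppose that a descendant $G_{j-1}$ with one face per component has been chosen. It is good, so Lemma \ref{l_arcs} gives $\Omega$ and $\cR$, and $\Omega$ lies on at most $2\sqrt E$ faces.

Take these face circles together with the circle of $V_{ij}$. Let $a_1,b_1,\dots,a_m,b_m$ be the ends of the chords of $V_{ij}$. Replace these points and the points of $\Omega$ by disjoint intervals. Draw the arrows of Lemma \ref{l_route} as chords between the intervals, with their ends in random order within each interval. On the face circles, attach them on the side facing away from $S(G_{j-1})$. Call the resulting diagram $C_{ij}$.

We sample $C_{ij}$ from $L_{ij}$. The number of arrows is Poisson with mean at most $4\beta P$, since $2m\leq|\Omega|$. Given this number, their ends are independent and uniform among the intervals. So, read in order, they form a uniform matching that is independent of the numbers of ends in the intervals. With probability $1-o(1)$ there are at most $n/2$ arrows, and we take for them a random set of chords of $L_{ij}$, randomly oriented. Then $C_{ij}$ arises from $L_{ij}$ by deleting chords and by dividing the circle into $O(\sqrt E)$ circles. In the exceptional case we use no arrows.

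Choose $R\in\cR$ by Lemma \ref{l_route}. Let $P_{ij}\subset S(G_{j-1})$ be the diagram formed by the face circles and the arcs of $R$. Cut along these arcs, delete at most $P$ edges to leave one face per component, and let $G_j$ be the core.

\emph{Putting the pieces together.} The diagrams $P_{i1},P_{i2},\dots$ lie disjointly in $S(L_i)$. By induction, $G_j$ and $P_{ij}$ have total length at most $3E(5K)^j$ there. Hence
$$\textstyle\bigsqcup_{i,j}(P_{ij}\sqcup C_{ij})\preceq_{N^t}U .$$
Let $Q_{ij}$ be the union of $P_{ij}$ and $C_{ij}$ along their common circles. Doubling these circles embeds $P_{ij}\sqcup C_{ij}$ in $Q_{ij}$ and loses at most $2\sqrt E$ of the genus. By Lemma \ref{l_comp}(b), $\bigsqcup Q_{ij}\preceq\bigsqcup(P_{ij}\sqcup C_{ij})$.

The routes are disjoint paths in $Q_{ij}$. Together with the circle of $V_{ij}$ they form a subdivision of the diagram $V_{ij}^-$ obtained by deleting from $V_{ij}$ the chords without a route. So $V^-=\bigsqcup V^-_{ij}$ satisfies $V^-\preceq_{N^t}U$. The expected proportion of deleted chords is at most $3\eps+o(1)$. By Markov's inequality there is an outcome in which all the above embeddings exist and this proportion is at most $8\eps$. Then $g(V^-)\geq(1-17\eps)g(V)$. Finally, $V^-\preceq V$. Delete edges to leave one face per component of $V^-$, and let $V'$ be the block given by Lemma \ref{l_comp}(a).
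\end{proof}

Put $\omega=2(\log N)^{-1/2}$. Then $T^{O(\log T)}\leq N^{\omega/2}$.

\begin{prp}\label{p_small}
For every $\eps\in(0,1)$ there is a $t_0>0$ such that the following holds for large $N$. Let $0\leq t\leq t_0$, and let $U,V$ be blocks with $g(V)\leq g(U)\leq N$ and
$$g(V)\leq(3-\eps)\,t\,g(U)+3 .$$
Then there is a block $J$ of genus $g(U)-g(V)$ such that $U$ and $V\sqcup J$ embed in each other with stretch $N^{t+\omega}$ and $N/T^{1/3}$ tubes.
\end{prp}

\begin{proof}
Increase $t$ to $\omega/2$ if it is smaller. We use Lemma \ref{l_most} with $\eps'=\eps/200$ and put $\alpha=18\eps'$. Split $U$ into blocks $U_i$ of genus $\lfloor(1-\alpha)\alpha^ig(U)\rfloor$, for $0\leq i\leq\log T$. Let $V_0=V$. As long as $g(V_i)\geq N/\sqrt T$, we have $g(V_i)\leq\alpha^ig(V)\leq(3-30\eps')t\,g(U_i)$, and the lemma gives
$$V_i^-\preceq_{N^t}U_i,\qquad V_i\preceq V_i^-\sqcup V_{i+1},\qquad g(V_{i+1})\leq\alpha g(V_i).$$
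This stops after at most $\log T$ rounds, and we supply the last $V_i$ by tubes. So $V$ embeds in $U$ with stretch $N^tT^{O(\log T)}$ and $O(N/\sqrt T)$ tubes. Now apply Lemma \ref{l_comp}(a). By (ii) the genus of $J$ is correct up to $O(N/\sqrt T)$, and we adjust it by adding or deleting pairs of chords.
\end{proof}

\section{Embedding a block of full genus}\label{s_full}

Simply repeating Proposition \ref{p_small} on the leftover block $J$ would be wasteful, because each round would work with a smaller surface. Instead we go back and forth between the two blocks. Call a number \emph{negligible} if it is at most $N\exp(-c(\log N)^{1/10})$ for a constant $c>0$.

\begin{prp}\label{p_full}
Let $\eps>0$, and let $U,V$ be blocks of the same genus, at most $N$. Then $V$ embeds in $U$ with stretch $N^{1/3+\eps}$. Moreover, some block $Z$ of the same genus embeds in both $U$ and $V$ with stretch $N^{1/6+2\eps}$. All these embeddings use a negligible number of tubes.
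\end{prp}

\begin{proof}
We may assume that $\eps$ is small. Call two unions of blocks $\Gamma,\Delta$ of equal genus \emph{$t$-linked} if:
\begin{itemize}[leftmargin=0.2in]
\item they embed in each other with stretch $N^t$;
\item for every $s\in[0,t]$, some union of blocks of the same genus embeds in $\Gamma$ with stretch $N^{s+\eps}$ and in $\Delta$ with stretch $N^{t-s+\eps}$.
\end{itemize}
We write $\Gamma\sim_t\Delta$. The \emph{error} of a link is the largest number of tubes or of components involved. The relation is symmetric, monotone in $t$, and preserved by disjoint unions. If $\Gamma\sim_t\Delta\sim_{t'}\Theta$, then $\Gamma\sim_{t+t'}\Theta$. Errors add in both operations. For $t\leq\eps$, the first condition implies the second.

Take $t_0$ from Proposition \ref{p_small} and put
$$\rho=\min(t_0,\eps/2),\qquad\eta_j=(1-\rho)^j,\qquad\tau_j=\frac{\rho\,\eta_j}{(3-\eps)(1-\rho)},\qquad d_j=\sum_{i<j}(\tau_i+3\omega).$$
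We claim that there is a constant $C$ such that the following holds for $j\leq r=\lceil(\log N)^{1/10}\rceil$.

\smallskip
\emph{If $U,V$ are blocks with $g(U)\leq N$ and $g(V)\leq(1-\eta_j)g(U)$, then $U\sim_{d_j}V\sqcup J$ for some block $J$, with error at most $C^jN/T^{1/3}$.}
\smallskip

For $j=0$ take $J=U$. Assume the claim for $j$, write $u=g(U)$, and let $g(V)\leq(1-\eta_{j+1})u$. Split $V$ into $V_1,V_2$ and $U$ into $U_1,U_2$, without loss of genus, so that
$$g(V_1)=\min(g(V),\lceil\rho u\rceil),\qquad g(U_1)=\lfloor(1-\eta_j)g(V_1)\rfloor .$$
First use the claim \emph{in the opposite direction}, to get $V_1\sim_{d_j}U_1\sqcup J_1$. We have $g(J_1)\leq\rho\eta_ju+2$ and $g(U_2)\geq(1-\rho)u-1$. So Proposition \ref{p_small} gives $U_2\sim_{\tau_j+\omega}J_1\sqcup U_3$, where $g(U_3)=u-g(V_1)$. Either $g(V_2)=0$, or $g(V_1)\geq\rho u$ and
$$g(V_2)\leq(1-\eta_j)u+\rho\eta_ju-g(V_1)\leq(1-\eta_j)g(U_3).$$
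In both cases the claim gives $U_3\sim_{d_j}V_2\sqcup J$. Altogether
$$U\ \sim_\omega\ U_1\sqcup U_2\ \sim_{\tau_j+\omega}\ (U_1\sqcup J_1)\sqcup U_3\ \sim_{d_j}\ V_1\sqcup(V_2\sqcup J)\ \sim_\omega\ V\sqcup J,$$
which proves the claim for $j+1$.

Now $d_r\leq\frac1{(3-\eps)(1-\rho)}+3r\omega\leq\frac13+\eps$, and both $\eta_rN$ and $C^rN/T^{1/3}$ are negligible. Given blocks $U,V$ of equal genus, delete $O(\eta_rN)$ chords from $V$ to get a block $V^*$ to which the claim applies. Then $V^*\sqcup J$ differs from $V$ in a negligible number of edges. Take $s=d_r/2$ and merge the resulting blocks to get $Z$.
\end{proof}

\section{Pants decompositions on graphs}\label{s_pants}

In this section $\plog$ stands for a quantity bounded by $(\log N)^{O(1)}$.

\subsection{Finishing a decomposition}
Proposition \ref{p_full} will give all but a negligible number of the curves we need. The rest of the surface can be decomposed by spending tubes generously.

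\begin{lem}\label{l_absorb}
Let $\eps\in(0,1)$ and $L\geq N^\eps$. Let $\Gamma$ be a cubic graph with $k\leq N$ vertices, embedded with tubes in a graph $Y$, with $\plog$ vertices in each vertex disk. Suppose that each face of $\Gamma$ has at most $L$ edges and length at most $L$. Then we can attach $k\cdot\plog$ more tubes to $S(\Gamma)$, with $\plog$ feet in each vertex disk of $Y$, so that the result is decomposed by curves of length $L\cdot\plog$.
\end{lem}

\begin{proof}
We alternate two operations. Suppose that all components of $\Gamma$ have at most $n$ vertices.

\emph{Copying.} For each edge of $\Gamma$ attach a tube whose feet lie on that edge, next to its two endpoints. The edge and the lower half of its tube form a closed curve of length at most $L+1$. The centers of the vertex disks and the upper halves of the tubes form a copy $\Gamma'$ of $\Gamma$, disjoint from these curves, in which every edge has length $1$. Cut along the curves and along $\partial S(\Gamma')$. Apart from $S(\Gamma')$, there is one piece for each face $f$ of $\Gamma$. It is the thickening of a ladder formed by $f$, the corresponding face of $\Gamma'$, and a rung at each corner. The ladder has total length at most $2L$, so (iv) decomposes this piece. By (iv) we can also finish the components of $\Gamma'$ with at most $N^\eps$ vertices.

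\emph{Splitting.} Consider a larger component of $\Gamma'$ and put $M=\lceil N^\eps\rceil$. Start with a spanning tree and add the other edges in $M$ nearly equal groups. The boundaries of the intermediate subgraphs are disjoint multicurves $\gamma_0,\dots,\gamma_{M-1}$, each passing every vertex at most three times. Mark each passage independently with probability $1/M$. With positive probability, each vertex has $O(\log N)$ marks, each $\gamma_i$ has $O(n/M+\log N)$ marks, and any $M\log^2N$ consecutive passages of a curve include a mark.

Number the marks along a curve $1,\dots,2j$, ignoring one if necessary. Join marks $i$ and $2j+1-i$ by a tube whose feet lie on the curve, and reconnect the curve through the tube, left side to left side. This splits it into $j+1$ curves of length $O(M\log^2N)$, and each tube adds one band to the region on either side. Every complementary component now has $-\chi=O(n/M+\log N)$.

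Apply Lemma \ref{l_hub} to these curves. Discard the contractible ones, make the others tight, cut along them and take the core. It suffices to decompose the thickening of this new cubic graph. Its components have $O(n/M+\log N)$ vertices, it has $O(\log N)$ vertices for each vertex of $\Gamma$, and its faces satisfy the hypothesis with $L\cdot\plog$ in place of $L$.

After $O(1/\eps)$ rounds no components are left.
\end{proof}

\subsection{Decompositions with tubes}

\begin{prp}\label{p_stable}
Let $\eps>0$. Let $Y$ be a connected graph with $N$ vertices and faces of length $\plog$, and let $N/\plog\leq m\leq N$. Then we can attach exactly $m$ tubes to $S(Y)$, with $\plog$ feet in each vertex disk, so that the result is decomposed by curves of length at most $N^{1/6+5\eps}$.
\end{prp}

\begin{proof}
Divide a spanning tree of the dual graph into subtrees with at most $T\cdot\plog$ vertices, all but one having at least $T$. Delete from $Y$ the edges dual to these subtrees. The resulting graph $Y^\circ$ has the same genus $g$ and few faces, each of length at most $T^2$. It is enough to treat $Y^\circ$ with a negligible number of tubes. Indeed, the unused tubes can be placed in $S(Y)\setminus S(Y^\circ)$, each with both feet in a vertex disk of its own. The components of this part are then thickenings of graphs of total length $O(T^2)$, and (iv) applies.

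\emph{A double.} Suppose that $g\geq2$; otherwise Lemma \ref{l_absorb} applies directly to the core of $Y^\circ$. By Lemma \ref{l_block} there are blocks $U,V$ of genus $\lfloor g/2\rfloor$ with $U\sqcup V\preceq Y^\circ$. Apply Proposition \ref{p_full} to $U$ and the mirror image of $V$. We get a block $Z$ such that $Z$ and its mirror image $\overline Z$ embed disjointly in $Y^\circ$.

The double of $S(Z)$ along its boundary contains $Z\sqcup\overline Z$, with two annuli as complement. Double an arc across each band. These curves cut the double into $4g(Z)$ pairs of pants, and each crosses $Z\sqcup\overline Z$ twice. Let $W$ be the union of $Z$, $\overline Z$ and the curves, with each crossing split into two vertices of degree $3$. Each pair of pants consists of three faces of $W$. By Lemma \ref{l_fill}, $W\preceq Z\sqcup\overline Z$. So $W$ embeds in $Y^\circ$ with stretch $N^{1/6+3\eps}$ and $q$ tubes, where $q$ is negligible. We may take $q\geq N/T$.

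\emph{Spreading the feet.} Lemma \ref{l_hub} embeds $W$ without tubes in a graph $Y'$ that has $O(q)$ new vertices. Put these in different vertex disks of $Y^\circ$, and use a tube for every edge that meets one of them. This embeds $Y'$, and hence $W$, in $Y^\circ$ with $O(q)$ tubes and at most six feet in each vertex disk. Apply Lemma \ref{l_hub} once more. Now $W\subset S(Y'')$, where $Y''$ has $O(1)$ vertices in each vertex disk of $Y^\circ$ and has $O(q)$ faces. These faces and our curves have length at most $N^{1/6+4\eps}$ in $Y''$.

\emph{The leftover.} Cap the faces of $Y''$. The closed surface has genus $g(W)+O(q)$. If the components of the complement of $W$ have genera $g_i$ and $b_i$ boundary curves, then $\sum(g_i+b_i-1)=O(q)$. So all but $O(q)$ faces of $W$ bound disks, and only $O(q)$ of these disks contain a cap. Hence all but $O(q)$ of the pairs of pants of the double appear in $S(Y'')$. The other components cut out by the curves have $O(q)$ boundary curves in total, and their total Euler characteristic is $O(q)$ in absolute value.

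Discard contractible curves and make the others tight. By (v), the core of these remaining components is a cubic graph with $O(q)$ vertices that satisfies the hypotheses of Lemma \ref{l_absorb} with $L=N^{1/6+4\eps}$. That lemma finishes the decomposition.
\end{proof}

\subsection{Removing the tubes}
We need two facts about a graph $Y$ with $N$ vertices and Cheeger constant at least $h\in(0,1]$. The first is a form of the minor universality of expanders \cite{KR}. The argument goes back to \cite{PRS}; see also \cite{Kri}. We include it because we need short paths.

\begin{lem}\label{l_minor}
There is a $c>0$ such that $Y$ contains a subdivision, with paths of length $O(h^{-1}\log N)$, of every abstract graph $H$ that has degrees at most $3$ and at most $ch^2N/\log N$ vertices.
\end{lem}

\begin{proof}
We maintain a partition of the vertices into sets $D$, $B$ and $F$, starting with everything in $F$. The set $B$ is a union of connected sets of size $O(h^{-1}\log N)$ that represent an induced subgraph of $H$ as a minor. Thus $|B|\leq hN/100$. At most $h|D|/2$ edges join $D$ to $F$.

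If one of the connected sets has no neighbor in $F$, move it to $D$. If a nonempty $S\subset F$ with $|S|\leq|F|/2$ sends at most $h|S|/2$ edges to $F\setminus S$, move it to $D$. We always have $h\min(|D|,N-|D|)\leq h|D|/2+3|B|$. Since $D$ grows by at most $N/2$ in one move, it follows that $|D|$ stays below $N/10$.

If neither move is possible, $F$ induces a graph of diameter $O(h^{-1}\log N)$. Then we can represent one more vertex of $H$ by a connected subset of $F$ touching the at most three required sets. The set $F$ shrinks at each step, so the process ends with $H$ as a minor. As degrees are at most $3$, this minor contains a subdivision.
\end{proof}

\begin{lem}\label{l_flow}
Let two sets of points of equal size be given in the vertex disks of $Y$, each with at most $d$ points in every disk. Then they can be matched by disjoint arcs in $S(Y)$ of length $O(h^{-1}\log N)$ that use each band $O(d/h)$ times.
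\end{lem}

\begin{proof}
By the max-flow min-cut theorem, there is an integer flow $f$ from the first set to the second with $|f|\leq\kappa=\lceil2d/h\rceil$. Choose it to minimize $\sum|f|$. If $|S|\leq N/2$, the net flow out of $S$ is at most $d|S|\leq\kappa|\partial S|/2$. So on at least a quarter of $\partial S$ the outward flow can be increased, and the same holds for the inward flow. Therefore any vertex can be joined to any other by a path of length $O(h^{-1}\log N)$ along which the flow can be increased. By minimality, $f$ contains no longer directed path and no directed circuit. Draw $|f|$ parallel strands in each band, and match incoming to outgoing ends without crossings in each vertex disk.
\end{proof}

\begin{proof}[Proof of Theorem D]
Bene\v s' network \cite{Ben} with $2m$ inputs and $2m$ outputs, where $m$ is a power of $2$, has $O(m\log m)$ vertices. It joins the inputs to the outputs in any prescribed order by vertex-disjoint paths of length $O(\log m)$. After splitting vertices, its degrees are at most $3$. By Lemma \ref{l_minor} there is an $m\geq N/\plog$ such that $Y$ contains disjoint subdivisions of this network and of $m$ copies of $K_{3,3}$, with paths of length $\plog$.

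Each copy of $K_{3,3}$ has positive genus as a ribbon graph. A minimal subgraph of positive genus in it thickens to a one-holed torus. Replace each of these $m$ subgraphs by the circuit that runs around its face, keeping the other edges attached. Call the result $Y_1$. It has between $N$ and $3N$ vertices, its faces have length $\plog$, and it contains the network. Also $h(Y_1)\geq1/\plog$, since we only replaced disjoint connected subgraphs of size $\plog$ by others.

Give $S(Y_1)$ a Riemannian metric in which all vertex disks and bands have a fixed shape. Call an arrangement of tubes \emph{standard} if the tubes are cylinders of length $1$ and the feet are round disks near the boundaries of the vertex disks, with a common radius and mutual distances at least $1/\plog$. We recover $S(Y)$ from $S(Y_1)$ by capping the $m$ new faces and attaching one standard tube at a vertex of each of them. The homeomorphism slides each tube onto the torus that was removed. It takes a closed curve of Riemannian length $\ell$ to a curve homotopic to a walk of $\ell\cdot\plog$ edges. Call these the \emph{true} tubes.

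Apply Proposition \ref{p_stable} to $Y_1$ and $m$. By a homeomorphism of each vertex disk, make the arrangement standard and straighten the chain of arcs from the proof of Lemma \ref{l_hub}. Also untwist the tubes. Each passage of a curve through a vertex disk crosses the chain at most twice. So every curve is now homotopic to one of Riemannian length at most $N^{1/6+5\eps}\cdot\plog$.

It remains to move these tubes onto the true ones. Lemma \ref{l_flow} gives disjoint arcs from their feet to the inputs of the network, and disjoint arcs from the outputs to the feet of the true tubes. Choose the paths through the network so that the two feet of each tube arrive at the two feet of a true tube. Each of the three systems of arcs has lengths $\plog$ and passes each vertex disk $\plog$ times, where it can be drawn by straight chords. So it can be thickened to disjoint strips of width $1/\plog$. Pushing the feet along these strips is a $\plog$-Lipschitz homeomorphism.

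The composition of the three pushes extends over the tubes. It carries our multicurve to one that decomposes $S(Y)$, and each curve is homotopic to a walk of at most $N^{1/6+6\eps}$ edges. Since $\eps$ is arbitrary, the theorem follows.
\end{proof}

\section{The pants length of a random surface}\label{s_final}

If a multicurve decomposes a closed surface of genus at least $2$, then removing contractible curves and parallel copies leaves a pants decomposition. So we only have to find suitable graphs.

\subsection{Hyperbolic surfaces}

\begin{proof}[Proof of Theorem C]
Let $h=(\log g)^{-A}$ and $\rho=ch$, with $c$ a small absolute constant. Around each closed geodesic shorter than $\rho$, remove the part of its collar bounded by the two equidistant curves of length $\rho$. Call the remaining surface $X^\circ$.

Let $S\subset X^\circ$ be a region of at most half the area, and let $\partial'S$ be the part of its boundary in the interior of $X^\circ$. From each point of $S\cap\partial X^\circ$, follow the orthogonal ray to the end of the collar. The rays that meet $\partial'S$ start from a set of length at most $\ell(\partial'S)$, because the rays diverge. The others stay in $S$ and sweep out area at least $1/(C\rho)$ per unit of length, for an absolute constant $C$. Hence
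$$h\,\mathrm{area}(S)\leq\ell(\partial S)\leq2\,\ell(\partial'S)+C\rho\,\mathrm{area}(S).$$
For small $c$ this gives $\ell(\partial'S)\geq\frac h4\,\mathrm{area}(S)$.

The injectivity radius of $X$ on $X^\circ$ is at least a constant times $\rho$. So $X^\circ$ has a triangulation of bounded degree by triangles that are uniformly bi-Lipschitz to an equilateral triangle of side $\rho$. Its dual graph $Y$ has on the order of $g/\rho^2$ vertices, faces of bounded length, and Cheeger constant at least a constant times $\rho h$. The surface $S(Y)$ is $X^\circ$ with some disks removed. The curves given by Theorem D, together with $\partial X^\circ$, decompose $X$, and their geodesic representatives have length $g^{1/6+o(1)}$ at most.
\end{proof}

\begin{proof}[Proof of Theorem A]
We have $\tpl\leq3g\cdot\pl$. So all lower bounds follow from Theorem \ref{t_gpy}, and it suffices to prove the upper bounds for $\pl$. The bound in probability follows from Theorem C and Theorem \ref{t_exp}(a). On the exceptional event we use $\pl=O(g)$ \cite{BS}, and get
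$$\mathbb E[\pl(X_g)]\leq g^{1/6+\eps}+O(g\cdot g^{-9/10}).\qedhere$$
\end{proof}

\subsection{Surfaces glued out of triangles}

\begin{proof}[Proof of Theorem B]
We work on the event of Theorem \ref{t_exp}(b). In the compact hyperbolic model, the upper bound is a case of Theorem C.

In a Riemannian model, the dual cubic graph is an expander, but it has long faces. Put a balanced binary tree in each long face and attach its leaves to new vertices on the sides of the face, one on each side. The resulting graph $Y$ has $O(N)$ vertices and faces of length $O(\log N)$. From every inner vertex of a tree, descend once to the right and then always to the left. These paths are edge-disjoint and end at distinct leaves. So all vertices of $Y$ are joined to vertices of the original graph by paths that use each edge a bounded number of times, and $h(Y)$ is bounded below. If each tree is drawn close to the common corner of the triangles around its face, all edges of $Y$ have bounded length. Theorem D now gives the upper bound.

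The lower bound in the Riemannian models is Theorem \ref{t_gpy}. For $S_C$, note that collapsing the cusp neighborhoods to the corners gives a uniformly Lipschitz map from $S_O$ to the equilateral surface. By Theorem \ref{t_exp}(b), the equilateral length of any homotopy class is therefore at most a constant times its length in $S_C$. So Theorem \ref{t_gpy} gives the lower bound here too.
\end{proof}

\end{document}
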